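\documentclass{llncs}

\usepackage[hmargin=1.5in,vmargin=1.5in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\usepackage{xspace}

\newcommand{\N}{\ensuremath{\mathbb{N}}}
\newcommand{\OO}{\ensuremath{\mathcal{O}}}
\newcommand{\Head}{\ensuremath{\mathsf{Head}}\xspace}
\newcommand{\Tail}{\ensuremath{\mathsf{Tail}}\xspace}

\spnewtheorem{observation}{Observation}{\bfseries}{\itshape}

\title{A Short Proof of a Constant Competitive Ratio for Online Machine Minimization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}

\maketitle

\begin{abstract}
In online machine minimization, preemptable jobs are revealed over time, and all of them have to meet their deadlines on as few machines as possible. Chen, Megow, and Schewior proved in 2015 that this problem has an $\OO(m^2\log m)$-competitive algorithm, where $m$ is the offline optimum. We give a short, self-contained proof of their theorem. It treats all jobs alike, and it bounds the waiting time of a job directly instead of tracing a failure back through the schedule. The proof also yields a stronger statement: our deterministic algorithm is $36$-competitive, and $9$-competitive if $m$ is given. To our knowledge, the best previous ratio was $\OO(\log\log m)$, and the existence of a constant ratio had been open since the work of Phillips et al.\ (STOC~1997).
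\end{abstract}

\section{Introduction}

An instance of the \emph{online machine minimization problem} consists of jobs with release dates, processing times, and hard deadlines. The scheduler learns of a job when it is released and may preempt and migrate it. It must meet every deadline, and the number of machines it opens is compared with the offline optimum~$m$. In the \emph{semi-online} variant, the scheduler is told $m$ at the start.

The main theorem of Chen, Megow, and Schewior~\cite{CMS15} states that the online problem has an $\OO(m^2\log m)$-competitive algorithm. We prove this theorem by a different and shorter argument, which gives the ratio~$36$.

\medskip
\noindent\textbf{Previous results.}
Phillips et al.~\cite{PSTW02} proved a lower bound of $5/4$ on the competitive ratio and an upper bound of $\OO(\log(p_{\max}/p_{\min}))$. The first bound in terms of $m$ alone is the one of~\cite{CMS15}. Its proof sets aside the ``loose'' jobs, which need only a constant fraction of their time windows. For the remaining ``tight'' jobs it combines techniques for agreeable and for laminar instances.

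The simplest earlier proof that we know, and the work closest to ours, is the subsequent $\OO(\log m)$ bound of the same authors~\cite{CMS18}. Besides a doubling argument, it has three parts. The first is an analysis of Earliest Deadline First on loose jobs. The second concerns a budgeting algorithm for tight jobs: starting from a failure, it recursively collects a ``critical'' pair of a job set and a set of times. The third is a new lower bound on the optimum, which rules out such a pair and is the source of the logarithm.

Azar and Cohen~\cite{AC18} improved the ratio to $\OO(\log m/\log\log m)$, and Im et al.~\cite{IMPS17} to $\OO(\log\log m)$. Both classify the jobs by relative laxity and use the algorithm of~\cite{CMS18} as a subroutine. Constant ratios were known for special cases, such as laminar or agreeable instances~\cite{CMS18} and unit jobs~\cite{DMPY14}. For general instances, the question is still listed as open in December 2026~\cite{Bid26}.

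\medskip
\noindent\textbf{Our Contribution.}
We cut the time window of a job $j$ into a \emph{head}, whose length is the laxity $\ell_j$, and a \emph{tail}, whose length is the processing time. A static priority rule gives the job a lead of $\ell_j/3$ during its head, unless it finishes there. It then suffices that the job waits for at most $\ell_j/3$ during its tail.

For this we consider, for each $j$ and $k$, the \emph{excess} over $k$ machines that is caused by job $j$ and the jobs released after it. This quantity depends only on the input. We feed it into an imaginary queue, and we offer the $k$-th machine to $j$ when this queue is busy but would be idle without $j$. Adding job $j$ has the same effect on the excess as removing one machine, up to a volume of $\ell_j$. This identity bounds the waiting time of $j$.

Thus the proof needs no classes of jobs, no recursively constructed failure set or critical pair, and no lower bound on the optimum beyond the obvious volume bound. We do not optimize the running time. Like the theorem in~\cite{CMS15}, ours concerns the competitive ratio on integral input. Our algorithm proceeds in unit time steps, so it is only pseudo-polynomial, whereas that of~\cite{CMS18} is polynomial.

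Several ingredients are borrowed. The contribution function and the use of doubling~\cite{CK06} for this problem are from~\cite{CMS15}; we use doubling in the form given in~\cite{Bid26}. Spending the laxity in equal shares, one per machine, goes back to~\cite{CMS15,CMS18}, and the priority for later releases is from~\cite{CMS18}. An offline quantity already steers the unit-job algorithm in~\cite{DMPY14}. Our rule for heads resembles the Shortest Job First rule in~\cite{IMPS17}, and Lemma~\ref{lem:excess}\,(ii) is the standard uncrossing argument for supermodular functions~\cite{Top78}. The new ingredient is the allocation of machines through queues of excess. Everything we use is proved below.

\smallskip
\noindent\textbf{Outline.}
Section~\ref{sec:pre} fixes the model, reduces to the semi-online problem, and deals with the heads. Section~\ref{sec:general} schedules the tails and proves the theorem.

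\section{Preliminaries}\label{sec:pre}

\noindent\textbf{Problem Definition.}
We use the model of~\cite{CMS15} and write $\N=\{0,1,2,\dots\}$. Each job $j\in J=\{1,\dots,n\}$ has a release date $r_j\in\N$, an integral processing time $p_j\ge1$, and an integral deadline $d_j\ge r_j+p_j$. A schedule is \emph{feasible} if it processes every job $j$ for $p_j$ time units within $I(j)=[r_j,d_j)$. At any time, a machine runs at most one job and a job occupies at most one machine. Preemption and migration are allowed at arbitrary real times. An online algorithm learns of $j$ at time $r_j$. It is \emph{$c$-competitive} if it feasibly schedules every instance on at most $c$ times the optimal number of machines.

\smallskip
\noindent\textbf{Notation.}
We number the jobs as they arrive, so that $r_1\le\dots\le r_n$, and we let $J_j=\{j,\dots,n\}$ and $J_{n+1}=\emptyset$. The \emph{laxity} of $j$ is $\ell_j=d_j-r_j-p_j$. Its \emph{head} is the interval $[r_j,r_j+\ell_j)$, and its \emph{tail} is $[r_j+\ell_j,d_j)$. A \emph{slot} is an interval $[t,t+1)$ with $t\in\N$. The total length of a finite union of intervals $T$ is denoted by $|T|$.

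\smallskip
\noindent\textbf{A Lower Bound on the Optimum.}
The \emph{contribution} of a job $j$ to $T$ is
\[
C(j,T)=\max\{0,\,|T\cap I(j)|-\ell_j\},
\]
and we put $C(S,T)=\sum_{j\in S}C(j,T)$ for $S\subseteq J$. A feasible schedule leaves $j$ unprocessed for only $\ell_j$ time units of $I(j)$, so it processes $j$ for at least $C(j,T)$ time units of $T$. Hence, if $J$ is feasible on $m$ machines, then
\begin{equation}\label{eq:volume}
C(S,T)\le m|T|.
\end{equation}

\smallskip
\noindent\textbf{Reduction to the Semi-Online Problem.}
Not knowing the optimum costs a factor of at most~$4$.

\begin{lemma}\label{lem:double}
Suppose that, for every integer $m\ge1$, some online algorithm $\mathsf A_m$ uses $\rho m$ machines and feasibly schedules all instances that are feasible on $m$ machines. Then there is a $4\rho$-competitive online algorithm.
\end{lemma}
\begin{proof}
When a job arrives, compute the smallest $a\in\N$ such that all jobs released so far are feasible on $2^a$ machines. Hand the job to $\mathsf A_{2^a}$, which opens its own machines when it receives its first job. By the choice made for the last of them, the jobs handed to $\mathsf A_{2^a}$ are feasible on $2^a$ machines, so they meet their deadlines. If $m$ is the optimum, every power $2^a$ that occurs is less than $2m$. These powers therefore sum to less than $4m$.
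\qed\end{proof}

From now on, we are given an integer $m$ such that $J$ is feasible on $m$ machines.

\medskip
\noindent\textbf{Scheduling Heads.}
Let $q_j=\min\{p_j,\ell_j/3\}$.

\medskip
\noindent\textbf{Algorithm \Head}: At any time, consider the jobs $j$ that are in their heads and have been processed for less than $q_j$. Run the $5m$ of them with the smallest $\ell_j$, breaking ties by index, or all of them if there are fewer.

\begin{lemma}\label{lem:head}
\Head processes every job $j$ for $q_j$ time units during its head.
\end{lemma}
\begin{proof}
Otherwise, $j$ waits for more than $2\ell_j/3$ time units of its head, during which all $5m$ machines are busy. The set $S$ of jobs that run at these times thus satisfies $\sum_{i\in S}q_i>10m\ell_j/3$. Each $i\in S$ has $\ell_i\le\ell_j$, and its head meets that of $j$. Hence the subinterval $[r_i,r_i+\ell_i+q_i)$ of $I(i)$ lies in $T=[r_j-\ell_j,\,r_j+7\ell_j/3)$, which gives $C(i,T)\ge q_i$. So $C(S,T)>10m\ell_j/3=m|T|$, contradicting~\eqref{eq:volume}.
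\qed\end{proof}

\section{$\OO(1)$-Competitiveness in the General Case}\label{sec:general}

The following theorem contains the $\OO(m^2\log m)$ bound of~\cite{CMS15}.

\begin{theorem}\label{thm:main}
Preemptive machine minimization has a deterministic $9$-competitive semi-online algorithm and a deterministic $36$-competitive online algorithm.
\end{theorem}

\subsection{Description of the Algorithm}

We run \Head on $5m$ machines. For the tails we open a \emph{pool} of $3m$ machines and $m$ further machines $M_1,\dots,M_m$.

\smallskip
\noindent\textbf{Excess.}
For $1\le j\le n+1$, $0\le k\le m$, and $t\in\N$, the \emph{excess} of $J_j$ over $k$ machines before time $t$ is
\[
f_{j,k}(t)=\max\bigl\{\,C(J_j,T)-k|T| \;:\; T\subseteq[0,t)\text{ is a union of slots}\,\bigr\},
\]
where $T=\emptyset$ is allowed. The function $f_{j,k}$ is nondecreasing, and $f_{j,k}(0)=0$. It does not depend on our schedule; in particular, finished jobs remain in $J_j$.

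\smallskip
\noindent\textbf{Queues.}
With a nondecreasing function $f\colon\N\to\N$ satisfying $f(0)=0$ we associate an imaginary, initially empty queue. At each time $t\in\N$, a volume of $f(t+1)-f(t)$ enters the queue. Whenever the queue is nonempty, it drains continuously at rate $3m$. Let $B(f)\subseteq[0,\infty)$ be the set of times at which it is nonempty, and abbreviate $B_{j,k}=B(f_{j,k})$.

\smallskip
\noindent\textbf{Scheduling.}
The \emph{level} of job $j$ at a real time $\tau$ is the smallest $k$ with $\tau\notin B_{j+1,k}$. It exists because~\eqref{eq:volume} gives $f_{j+1,m}=0$ and hence $B_{j+1,m}=\emptyset$.

\medskip
\noindent\textbf{Algorithm \Tail}: At time $\tau$, consider each unfinished job $j$ whose tail contains $\tau$, and let $k$ be its level.
\begin{itemize}
\item If $k=0$, run $j$ in the pool.
\item If $k\ge1$ and $\tau\in B_{j,k}$, run $j$ on $M_k$.
\item Otherwise, $j$ waits.
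\end{itemize}

This is an online algorithm. Its decisions in the slot $[t,t+1)$ depend only on the values of the excess functions at $0,\dots,t+1$, and jobs released after time $t$ contribute nothing to subsets of $[0,t+1)$. (Each value is a finite maximum. It can also be read off a minimum cut in the flow network of Horn~\cite{Horn74}.)

\subsection{Analysis of the Algorithm}

We need one fact about queues and three about the excess. From them we deduce that \Tail overloads no machine and that no job waits for long.

\begin{observation}\label{obs:queue}
Consider the queues of $f$ and $g$, and suppose that $g-f$ is nondecreasing on $\{0,\dots,d\}$. Then, within $[0,d)$, the set $B(f)$ is contained in $B(g)$, and $B(g)\setminus B(f)$ has length at most $(g(d)-f(d))/(3m)$.
\end{observation}
\begin{proof}
Cancel all arrivals from time $d$ on, which changes nothing within $[0,d)$. The queue of $g$ now always receives at least as much as that of $f$, so it never holds less. Thus $B(f)\subseteq B(g)$, and these sets have lengths $f(d)/(3m)$ and $g(d)/(3m)$.
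\qed\end{proof}

\begin{lemma}\label{lem:excess}
The excess has the following properties.
\begin{enumerate}[(i)]
\item $f_{j,0}(t+1)-f_{j,0}(t)$ is the number of jobs in $J_j$ whose tails contain $[t,t+1)$.
\item If $i\le j$ and $h\le k$, then $f_{i,h}-f_{j,k}$ is nondecreasing.
\item If $j\in J$, $k\ge1$, and $t\le d_j$, then
\[
f_{j,k}(t)=\max\{f_{j+1,k}(t),\;f_{j+1,k-1}(t)-\ell_j\}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(i) For $k=0$, the maximum is attained by $T=[0,t)$. The contribution of a job to $[0,t)$ is the length of the part of its tail that lies before $t$.

(ii) Let $X$ attain $f_{i,h}(t)$, and let $Y$ attain $f_{j,k}(t+1)$. Since $x\mapsto\max\{0,x-\ell_u\}$ is convex, every job $u\in J_j$ satisfies
\[
C(u,X\cup Y)+C(u,X\cap Y)\ge C(u,X)+C(u,Y).
\]
Every job $u\in J_i\setminus J_j$ satisfies $C(u,X\cup Y)\ge C(u,X)$. Moreover,
\[
h|X\cup Y|+k|X\cap Y|=h|X|+k|Y|-(k-h)|Y\setminus X|\le h|X|+k|Y|.
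\]
Using $X\cup Y\subseteq[0,t+1)$ as a candidate for $f_{i,h}(t+1)$ and $X\cap Y\subseteq[0,t)$ as a candidate for $f_{j,k}(t)$, we obtain
\[
f_{i,h}(t+1)+f_{j,k}(t)\ge f_{i,h}(t)+f_{j,k}(t+1).
\]

(iii) No job of $J_j$ is released before $r_j$, so in all three maxima we may restrict to sets $T$ without slots before $r_j$. As $t\le d_j$, such a set lies in $I(j)$. Therefore $C(j,T)=\max\{0,|T|-\ell_j\}$, and
\[
C(J_j,T)-k|T|=\max\bigl\{C(J_{j+1},T)-k|T|,\;C(J_{j+1},T)-(k-1)|T|-\ell_j\bigr\}.
\]
Maximizing over $T$ gives the claim.
\qed\end{proof}

\begin{lemma}\label{lem:machines}
At any time, \Tail runs at most one job on each machine $M_k$ and at most $3m$ jobs in the pool.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:excess}\,(ii) and Observation~\ref{obs:queue}, we have $B_{1,k}\supseteq\dots\supseteq B_{n+1,k}$. Job $j$ uses $M_k$ only during $B_{j,k}\setminus B_{j+1,k}$, and these sets are disjoint for different $j$.

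Suppose that more than $3m$ jobs are sent to the pool at a time $\tau$ in the slot $[t,t+1)$, and let $j$ be the one with the smallest index. The others belong to $J_{j+1}$, and their tails contain the whole slot. By Lemma~\ref{lem:excess}\,(i), the queue of $f_{j+1,0}$ receives a volume of at least $3m$ at time $t$, so it is nonempty throughout the slot. Then $\tau\in B_{j+1,0}$, although $j$ has level $0$, a contradiction.
\qed\end{proof}

\begin{lemma}\label{lem:wait}
Every job $j$ waits for at most $\ell_j/3$ time units during its tail.
\end{lemma}
\begin{proof}
If $j$ waits at a time $\tau$ in its tail, then it has some level $k\in\{1,\dots,m\}$, and $\tau\in B_{j+1,k-1}\setminus B_{j,k}$. By Lemma~\ref{lem:excess}\,(iii), we have
\[
f_{j+1,k-1}-f_{j,k}=\min\{f_{j+1,k-1}-f_{j+1,k},\;\ell_j\}\qquad\text{on }\{0,\dots,d_j\}.
\]
The right-hand side is at most $\ell_j$, and it is nondecreasing by Lemma~\ref{lem:excess}\,(ii). By Observation~\ref{obs:queue}, the part of $B_{j+1,k-1}\setminus B_{j,k}$ before $d_j$ has length at most $\ell_j/(3m)$. Summing over the $m$ values of $k$ proves the lemma.
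\qed\end{proof}

\begin{proof}[Theorem~\ref{thm:main}]
By Lemma~\ref{lem:machines}, \Head and \Tail together need at most $5m+3m+m=9m$ machines. The head and the tail of a job are disjoint, so no job runs on two machines at once. By Lemma~\ref{lem:head}, job $j$ either finishes in its head or is processed there for $\ell_j/3$ time units. In the second case, $p_j-\ell_j/3$ units remain. The tail has length $p_j$, so by Lemma~\ref{lem:wait} they are completed by time $d_j$. This proves the semi-online bound, and Lemma~\ref{lem:double} with $\rho=9$ gives the online bound.
\qed\end{proof}

\begin{thebibliography}{10}

\bibitem{AC18}
Azar, Y., Cohen, S.: An improved algorithm for online machine minimization. Oper. Res. Lett. 46(1), 128--133 (2018)

\bibitem{Bid26}
Bidlingmaier, G.A.: Minimum-energy scheduling with wake-up costs: Online equivalence and offline complexity. arXiv:2612.08972 (2026)

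\bibitem{CMS15}
Chen, L., Megow, N., Schewior, K.: An $\OO(m^2\log m)$-competitive algorithm for online machine minimization. arXiv:1506.05721v1 (2015)

\bibitem{CMS18}
Chen, L., Megow, N., Schewior, K.: An $\OO(\log m)$-competitive algorithm for online machine minimization. SIAM J. Comput. 47(6), 2057--2077 (2018). Preliminary version in SODA 2016

\bibitem{CK06}
Chrobak, M., Kenyon-Mathieu, C.: Competitiveness via doubling. SIGACT News 37(4), 115--126 (2006)

\bibitem{DMPY14}
Devanur, N., Makarychev, K., Panigrahi, D., Yaroslavtsev, G.: Online algorithms for machine minimization. arXiv:1403.0486 (2014)

\bibitem{Horn74}
Horn, W.A.: Some simple scheduling algorithms. Naval Res. Logist. Quart. 21(1), 177--185 (1974)

\bibitem{IMPS17}
Im, S., Moseley, B., Pruhs, K., Stein, C.: An $\OO(\log\log m)$-competitive algorithm for online machine minimization. In: Proc. of RTSS (2017). arXiv:1708.09046

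\bibitem{PSTW02}
Phillips, C.A., Stein, C., Torng, E., Wein, J.: Optimal time-critical scheduling via resource augmentation. Algorithmica 32(2), 163--200 (2002). Preliminary version in STOC 1997

\bibitem{Top78}
Topkis, D.M.: Minimizing a submodular function on a lattice. Oper. Res. 26(2), 305--321 (1978)

\end{thebibliography}

\end{document}
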